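\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Kt}{\mathsf{Kt}}
\newcommand{\MKtP}{\mathsf{MKtP}}
\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator*{\Exp}{\mathbf{E}}

\title{Levin's $\Kt$ Complexity Is Not Computable in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Levin's complexity $\Kt(x)$ is the least value of $|p|+\lceil\log t\rceil$ over programs $p$ that print $x$ in $t$ steps. Allender, Buhrman, Kouck\'y, van Melkebeek and Ronneburger (FOCS 2002) asked whether it can be computed in polynomial time. Strong lower bounds are now known for its randomized and nondeterministic variants, but for $\Kt$ itself only linear time has been ruled out.

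We prove that $\MKtP\notin\mathsf{P}$. In fact, for some $\delta>0$, no deterministic algorithm running in time $2^{n^\delta}$ estimates $\Kt$ within additive error $\delta\log n$. The result uses no complexity assumption. It holds for the Hennie--Stearns universal machine, and for every universal machine whose overhead in moving a simulated head is polylogarithmic in the space used on that tape. We also show that relativizing proofs cannot improve the additive error by more than a constant factor.

The proof diagonalizes with many programs at once. Each of them examines a small share of the competing descriptions and proposes a list of strings. If all proposed strings were compressible, their descriptions would carry messages between these programs, and we choose the messages so that this is contradictory.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

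\subsubsection{Context and Motivation}

How hard is it to tell whether a string has a description that is both short and fast? Fix a universal machine $U$ and, following Levin \cite{Lev84}, let
\[
\Kt(x)=\min\{\,|p|+\lceil\log t\rceil \;:\; U(p)\text{ halts with output }x\text{ within }t\text{ steps}\,\}.
\]
The problem $\MKtP$ asks, given $(x,1^s)$, whether $\Kt(x)\le s$. Exhaustive search solves it in exponential time. Allender, Buhrman, Kouck\'y, van Melkebeek and Ronneburger \cite{ABKMR06} showed that it is complete for $\mathsf{EXP}$ under $\mathsf{P}/\poly$ reductions and under $\mathsf{NP}$ reductions. The time hierarchy theorem does not apply to such reductions, and they asked whether the problem might lie in $\mathsf{P}$. It has since become a central problem of meta-complexity. For instance, its average-case hardness characterizes one-way functions \cite{LP21}.

Unconditional lower bounds are known once descriptions may use more resources. For the randomized measure $\mathsf{rKt}$, Oliveira \cite{Oli19} proved a quasi-polynomial bound and Hirahara \cite{Hir22} an exponential one. For the nondeterministic measure $\mathsf{nKt}$, the bound against $\mathsf{NP}\cap\mathsf{coNP}$ of \cite{AKRR11} was recently made exponential by Goldberg, Hu, Lu, Lyu and Oliveira \cite{GHLLO26}. These exponential bounds rest on the reconstruction procedure of a pseudorandom generator. The measure must either absorb the random bits of that procedure or remove them by guessing a hard string, and $\Kt$ can do neither. Accordingly, \cite{GHLLO26} derives a lower bound for $\MKtP$ only from a symmetry of information hypothesis, and lists $\MKtP\notin\mathsf{P}$ as open. The survey \cite{GNO26} gives another conditional route, through learning algorithms.

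Much less is known unconditionally about $\Kt$. Hirahara \cite{Hir20} proved a lower bound against $\mathsf{P}$-uniform $\mathsf{ACC}^0$. For general deterministic algorithms, the best bound is Brandt's $\MKtP\notin\DTIME[O(n)]$ \cite{Bra24}. Ren and Santhanam \cite{RS22} gave an oracle relative to which $\Kt$ can be approximated within a factor of $2+\varepsilon$ in polynomial time. The original question has remained open:

\begin{center}
\emph{Can $\Kt$ be computed in deterministic polynomial time?}
\end{center}

\subsubsection{Summary of Contributions}

\begin{enumerate}
\item We answer the question negatively for the standard universal machine and a broad class of others. The lower bound is $2^{n^\delta}$, and it applies to the set of $\Kt$-random strings at every linear threshold.
\item The bound survives an additive error of $\delta\log n$. We give an oracle relative to which additive error $O(\log n)$ is achievable in polynomial time, so our gap has the largest order that a relativizing proof can reach.
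\item We prove the same bound under two other conventions for programs and running times, including the length-prefixed format of \cite{GHLLO26}.
\end{enumerate}

\paragraph{Broader Perspective.} Diagonalization can be viewed as the task of finding a string missing from a given table, a view developed by Vyas and Williams \cite{VW23}. Our main tool (Theorem~\ref{thm:avoid}) is a distributed solution to this task. Players who cannot communicate each read a tiny part of the table and name a list of candidates. The lists together are far smaller than the table, yet one of them always contains a missing string.

\subsection{Results}

\paragraph{The Universal Machine.} The value of $\Kt$ depends on the overhead of $U$. One usually requires $U$ to simulate $t$ steps of any fixed machine in $O(t\log t)$ steps, citing Hennie and Stearns \cite{HS66}. We use a slightly finer property of their simulation: the logarithm is that of the space used on the tape whose head is moving.

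\begin{definition}[Locally Efficient Machine]\label{def:local}
Suppose that a computation of a multitape Turing machine takes $t$ steps, during which head $j$ moves $k_j$ times and visits $S_j$ cells. Its \emph{$a$-cost} is
\[
t+\sum_j k_j(\log S_j)^a .
\]
A machine $U$ is \emph{locally efficient} if there is an integer $a\ge1$ with the following property. For every machine $V$ there is a constant $C$ such that, whenever $V$ outputs $x$ on input $u$ with $a$-cost $T$, some program of length at most $|u|+C$ makes $U$ output $x$ within $C(T+|u|)$ steps.
\end{definition}

The Hennie--Stearns universal machine is locally efficient with $a=1$. So is any machine that simulates two-tape machines with constant-factor overhead (Lemma~\ref{lem:HS}).

\subsubsection{Unconditional Lower Bounds for $\Kt$}

For a function $s$, let $\mathcal{R}_{\Kt[s]}=\{x:\Kt(x)\ge s(|x|)\}$.

\begin{theorem}[Hardness of Computing $\Kt$]\label{thm:main}
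For every locally efficient $U$ there is $\delta>0$ such that
\[
\MKtP\notin\DTIME\big[2^{n^\delta}\big].
\]
In particular, $\MKtP\notin\mathsf{P}$. The same bound holds for $\mathcal{R}_{\Kt[\gamma n]}$, for every rational $0<\gamma\le1$.
\end{theorem}

For the Hennie--Stearns machine one can take $\delta=1/42$; we have not optimized this. Theorem~\ref{thm:main} follows from a lower bound for a gap problem.

\begin{theorem}[Hardness of Estimating $\Kt$]\label{thm:gap}
For every locally efficient $U$ and every $0<\eta<1$ there is $\delta>0$ such that the following holds. Let $s(n)$ be an integer function computable in time $\poly(n)$, with $n^\eta\le s(n)\le n$ for large $n$. Let $\cA$ be a deterministic algorithm running in time $2^{n^\delta}$ for large $n$. Then, for every sufficiently large power of two $n$, there is $x\in\bits^n$ such that
\begin{itemize}
\item $\Kt(x)\le s(n)-\delta\log n$ and $\cA$ rejects $x$, or
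\item $\Kt(x)>s(n)$ and $\cA$ accepts $x$.
\end{itemize}
\end{theorem}

\subsubsection{A Logarithmic Gap Is the Limit of Relativizing Proofs}

The next result sharpens the factor $2+\varepsilon$ of \cite{RS22} to an additive logarithmic term.

\begin{theorem}[Relativization Barrier for Larger Gaps]\label{thm:oracle}
Theorem~\ref{thm:gap} holds relative to every oracle. On the other hand, for every locally efficient oracle machine $U$ there are an oracle $\cO$ and a polynomial-time algorithm with access to $\cO$ that, on every $x\in\bits^n$, outputs a number $k$ with
\[
k\le\Kt^{\cO}(x)\le k+O(\log n).
\]
\end{theorem}

\subsubsection{Other Conventions}

Changing the machine model can change $\Kt$ by a logarithmic term, so other conventions need a separate check. Fix a prefix-free, polynomial-time decodable encoding $\langle M\rangle$ of multitape machines. Call it \emph{sparse} if, for some $\xi>0$, the encodings of length $i$ lie in a set of $O(2^{(1-\xi)i})$ strings that can be listed at $O(i)$ steps per element. An example is a transition table written over seven letters, with three bits per letter.

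\begin{theorem}[Hardness Under Other Conventions]\label{thm:other}
For a sparse encoding, the conclusions of Theorems~\ref{thm:main} and~\ref{thm:gap} also hold in each of the following settings.
\begin{enumerate}
\item[(i)] A program is a string $\langle M\rangle\alpha$, and its running time is the number of steps that $M$ itself takes on input $\alpha$.
\item[(ii)] A program is a string $s_\alpha01\langle M\rangle\alpha$, where $s_\alpha$ is $|\alpha|$ in binary with every bit doubled, as in \cite{GHLLO26}. Time is counted on any machine $U$ that accepts only such programs and simulates $t\ge|\alpha|$ steps of each fixed $M$ in $O(t\log t)$ steps.
\end{enumerate}
\end{theorem}

\paragraph{Scope.} Our proof does not cover unrestricted programs on a machine known only to have $O(t\log t)$ overhead. It also does not cover optimal prefix-free machines, or the variant of $\Kt$ in \cite{ABKMR06} in which a program answers queries about single bits of $x$. The bounds are for deterministic algorithms; extending them to zero-error randomized algorithms would separate $\mathsf{EXP}$ from $\mathsf{ZPP}$. We do not know whether $2^{n^\delta}$ can be raised to $2^{\Omega(n)}$.

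\section{Techniques}

We outline the proof of Theorem~\ref{thm:gap}. Suppose that $\cA$ decides whether $\Kt(x)\le s$ in time $2^\nu$, where $\nu\approx n^\delta$. As in \cite{Hir20,Bra24}, we want to use $\cA$ to find a string of complexity above $s$ so quickly that the search itself describes the string too cheaply.

\paragraph{A small list with a complex member.} Let $W=2^{s-2\nu}$. Given a list of $W$ strings, one of which has complexity above $s$, the algorithm $\cA$ finds such a string in about $2^{s-\nu}$ steps. So the only issue is the time needed to produce the list.

Programs shorter than $s-3\nu$ have far fewer than $W$ outputs in total, and we need not run them. Every other relevant program is \emph{fast}, since it must halt within $2^{3\nu}$ steps. Running all fast programs takes $\Theta(\nu2^s)$ steps. After that, we could list strings beginning with a prefix that is rare among their outputs. This misses a contradiction by a factor of only $\nu$, times the overhead of $U$. If programs carry a length field, so few strings are programs that this factor is recovered at once, which gives Theorem~\ref{thm:other}(ii). In general it has to come from elsewhere.

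\paragraph{Sharing the work among programs of many lengths.} For each $v$, the programs of length $v$ may together spend $2^s$ steps while keeping their cost at most $s$. Using $\Lambda$ different lengths therefore multiplies the available time by $\Lambda$. This exploits the fact that the length of a program carries information for free, which also underlies Martin-L\"of's theorem on complexity oscillations \cite{ML71}.

We introduce a \emph{player} for each nonempty string $u$ of length at most $\Lambda$, and assign it a share $\mu(u)=2^{-|u|}/\Lambda$ of the work. The shares sum to one, and each player has a factor of $\Lambda$ to spare. We take $\Lambda$ to be a large power of $\nu$.

The difficulty is that the players cannot pool what they see. Each reads a small part of the table of outputs of fast programs, and must then name its share of the $W$ candidates. An adversary who fills in the table has room for every candidate and for many decoys besides.

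\paragraph{Using the table as a communication channel.} Suppose that the adversary does place the candidates in the table. Then some candidates of one player appear among the entries read by another. We let each player's list be an error-correcting encoding of a \emph{label}. Each player first decodes all the labels it can from its own entries, and then chooses its label to be a successor of all of them. If each player in a short cycle decodes the label of the previous one, we have a contradiction.

Integers cannot serve as labels, because a decoy may carry the largest one. We need a finite successor relation with no short cycles in which every small set has a common successor. Such relations were first constructed by Anbalagan, Huang, Lovett, Norin, Vetta and Wu \cite{AHLNVW15}, using a theorem of Haight in additive number theory. We need explicit size bounds and give a direct construction. It extends an idea from the bounded labels of Alon et al.\ \cite{AADDPT15}, which exclude cycles of length two. The code and its decoder follow Sudan \cite{Sud97} and Sudan, Trevisan and Vadhan \cite{STV01}.

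\paragraph{Forcing a short cycle.} We give every table entry $R=O(\nu)$ independently chosen readers. Only a $\mu(A)^R$ fraction of the entries is then read exclusively by a set $A$ of players. This leaves too little room to hide the lists of an eighth of the players from more than an eighth of the players. A digraph with this expansion property has a cycle of length $O(\Lambda)$. The repeated reading costs a factor of $R$, which the factor $\Lambda$ absorbs.

\section{Preliminaries}

\subsection{Notation and Computational Model}

Logarithms are to base two, $[k]=\{1,\dots,k\}$, and $\circ$ denotes concatenation. Machines are deterministic multitape Turing machines that write at most one output bit per step. Outside Section~\ref{sec:other}, every binary string may serve as a program for $U$.

If $|x|=n$ and $\Kt(x)\le s$, then some program $p$ outputs $x$ within $2^{s-|p|}$ steps. Printing $x$ takes at least $n$ steps, so
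\begin{equation}\label{eq:len}
|p|\le s-\log n .
\end{equation}

\subsection{Locally Efficient Machines}

\begin{lemma}[Following \cite{HS66}]\label{lem:HS}
The Hennie--Stearns universal machine is locally efficient with $a=1$. So is every machine that simulates each two-tape machine with a constant factor in time and an additive constant in program length.
\end{lemma}

\begin{proof}
Recall the simulation from \cite{HS66} (see also \cite[Section 1.7]{AB09}). Each tape of $V$ is stored on its own tracks. On both sides of a fixed origin, these are divided into zones $0,1,2,\dots$, where zone $i$ has size $\Theta(2^i)$ and is initially half full. A head move is simulated by a shift of that tape's tracks only. A shift of order $i$ takes $O(2^i)$ steps and leaves the zones below $i$ half full.

A shift of order at least $i$ occurs only when all zones below $i$ on one side are empty. This requires a net displacement of $\Omega(2^i)$ of the simulated head since the previous such shift, or since the start. Hence tape $j$ undergoes $O(k_j/2^i)$ shifts of order $i$, and none of order above $\log S_j+O(1)$. Its shifts take $O(k_j(1+\log S_j))$ steps in total.

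Apart from shifts, the simulation spends $O(|u|)$ steps on the input and $O(1)$ steps per simulated step, with constants depending on $V$. The program consists of a self-delimiting description of $V$ followed by $u$. This proves the first statement. The second follows because the simulator of $V$ is itself a two-tape machine.
\end{proof}

\section{Useful Combinatorial Results}

\subsection{Labels with Common Successors and No Short Cycles}

Fix integers $L,g\ge1$ and let $Q=(L+1)^g$. A \emph{label} is a function $f\colon[Q]\to\{0,\dots,g\}$ that has exactly one zero, denoted $r(f)$, and satisfies
\[
|\{q:f(q)\le j\}|\le(L+1)^j\qquad\text{for all }0\le j<g .
\]
Intuitively, $r(f)$ is the name of the label, and $f(q)$ records how many generations ago the name $q$ was used. We write $f\prec f'$ if
\[
f'(q)\le f(q)+1\ \text{ for all }q\in[Q],\qquad\text{and}\qquad f(r(f'))=g .
\]

\begin{lemma}[Successor Lemma]\label{lem:labels}
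\leavevmode
\begin{enumerate}
\item[(i)] Given a set $\cL$ of at most $L$ labels, one can compute in time $\poly(Q)$ a label $f'$ with $f\prec f'$ for all $f\in\cL$.
\item[(ii)] There is no cycle $f_0\prec f_1\prec\dots\prec f_k=f_0$ with $1\le k\le g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At most $L(L+1)^{g-1}<Q$ points $q$ satisfy $f(q)<g$ for some $f\in\cL$. Let $r$ be the least point that does not. Set $f'(r)=0$, and for $q\ne r$ let $f'(q)$ be the minimum of $g$ and the numbers $f(q)+1$ with $f\in\cL$. Then $r$ is the only zero of $f'$. For $1\le j<g$,
\[
|\{q:f'(q)\le j\}|\le1+L(L+1)^{j-1}\le(L+1)^j .
\]
So $f'$ is a label, and $f\prec f'$ for every $f\in\cL$ by construction.

(ii) Let $r=r(f_0)$. By induction $f_j(r)\le j$, so $f_{k-1}(r)<g$. But $f_{k-1}\prec f_k=f_0$ requires $f_{k-1}(r)=g$.
\end{proof}

\subsection{Short Cycles from the Expansion of Large Sets}

For a set $A$ of vertices in a digraph, let $\Gamma(A)$ be the set of heads of edges whose tail lies in $A$. Loops are allowed. The proof below uses the standard device of discarding a largest non-expanding set (see, e.g., \cite{Kri19}).

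\begin{lemma}[Short Cycle Lemma]\label{lem:cycle}
Let $\mu$ be a probability distribution on the vertices of a digraph that gives every vertex weight at least $2^{-B}$, where $B\ge3$ is an integer. Suppose that $\mu(\Gamma(A))\ge7/8$ whenever $\mu(A)\ge1/8$. Then the digraph has a closed walk of positive length at most $2B$.
\end{lemma}

\begin{proof}
Write $\overline\Gamma(A)=A\cup\Gamma(A)$. Let $A^*$ be a set of maximum weight subject to
\[
\mu(A^*)<1/8\qquad\text{and}\qquad\mu(\overline\Gamma(A^*))\le2\mu(A^*).
\]
The empty set satisfies both conditions, so $A^*$ exists.

Fix a vertex $u\notin A^*$. Put $A_0=\{u\}$ and $A_{j+1}=\overline\Gamma(A_j)\setminus A^*$. Each $A_j$ contains $u$, is disjoint from $A^*$, and consists of vertices reachable from $u$ in at most $j$ steps. If $\mu(A_j\cup A^*)<1/8$, then the maximality of $A^*$ gives
\[
2\mu(A_j)+2\mu(A^*)<\mu(\overline\Gamma(A_j\cup A^*))\le\mu(A_{j+1})+\mu(\overline\Gamma(A^*)),
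\]
and so $\mu(A_{j+1})>2\mu(A_j)$. Since $\mu(A_0)\ge2^{-B}$, there is $j\le B-3$ with $\mu(A_j\cup A^*)\ge1/8$. For this $j$,
\[
\mu(\Gamma(A_j))\ge\mu(\Gamma(A_j\cup A^*))-\mu(\Gamma(A^*))\ge7/8-2/8=5/8 .
\]

Say that $u$ \emph{reaches} $w$ if there is a walk from $u$ to $w$ of length between $1$ and $B$. We have shown that every $u\notin A^*$ reaches a set of weight at least $5/8$. Thus, for independent $u,w\sim\mu$, the vertex $u$ reaches $w$ with probability at least $\frac78\cdot\frac58>\frac12$. By symmetry, so does $w$ reach $u$. Both events therefore hold for some pair, and joining the two walks proves the lemma.
\end{proof}

\section{Avoiding a Table by Reading Parts of It}\label{sec:avoid}

\subsection{Parameters}

Fix $a$, $\eta$ and the function $s$ as in Definition~\ref{def:local} and Theorem~\ref{thm:gap}. Let $n=2^m$ be sufficiently large, write $s=s(n)$, and set
\[
\delta=\frac1{\lceil(a+4)(2a+6)/\eta\rceil},\qquad \nu=2^{\lceil\delta m\rceil},\qquad\Lambda=\nu^{a+4}.
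\]
Then $n^\delta\le\nu<2n^\delta$, and
\begin{equation}\label{eq:sizes}
\Lambda^{2a+5}\le s\le n\le2^\nu .
\end{equation}
The remaining parameters are as follows.
\begin{center}
\begin{tabular}{ll}
$B=\Lambda+\log\Lambda$ & length of a block\\
$R=16\nu$ & number of readers of a table entry\\
$Z=2^{2\nu}$, \ $W=2^s/Z$ & $W$ is the total number of candidates\\
$\varepsilon=2^{-\Lambda-7}$ & decoding threshold\\
$L=2^{5\Lambda}-1$, \ $g=4\Lambda$, \ $Q=2^{20\Lambda^2}$ & parameters of Lemma~\ref{lem:labels}\\
$b=21\Lambda^2$, \ $\F=\F_{2^b}$ & field for the code\\
$d=B+2b+2\nu$, \ $J=2^{s-d}$ & length of a key, and candidates per key
\end{tabular}
\end{center}
By \eqref{eq:sizes}, we have $d\le s$, $\;RB\le s-3\nu$ and $128R\le n$.

\subsection{Players, Readers and Candidates}

\paragraph{Players.} The set $\cP$ of \emph{players} consists of the nonempty strings of length at most $\Lambda$, so $|\cP|<2^{\Lambda+1}$. The weights $\mu(u)=2^{-|u|}/\Lambda\ge2^{-B}$ form a probability distribution on $\cP$.

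A \emph{block} is a $B$-bit string. Its first $\log\Lambda$ bits specify a number $v\in[\Lambda]$, and its \emph{owner} is the player formed by the next $v$ bits. Thus $u$ owns a $\mu(u)$ fraction of all blocks.

\paragraph{Readers.} Let
\[
D=\{p\in\bits^*: s-3\nu\le|p|\le s-m\},\qquad\text{so that}\qquad |D|<2^{s+1}/n .
\]
A \emph{table} is any function $\cT\colon D\to\bits^n\cup\{\bot\}$. The first $RB$ bits of $p\in D$ form $R$ blocks, and the $j$-th \emph{reader} of $p$ is the owner of the $j$-th block. Let $D_w$ be the multiset containing $p$ once for each $j$ such that $w$ is the $j$-th reader of $p$. The blocks of a uniformly random $p\in D$ are uniform and independent. Hence, for $w\in\cP$ and $A\subseteq\cP$,
\begin{equation}\label{eq:readers}
|D_w|=R\mu(w)|D|,\qquad
|\{p\in D:\text{all readers of }p\text{ lie in }A\}|=\mu(A)^R|D| .
\end{equation}

\paragraph{Candidates.} Identify $\F$ with $\bits^b$ through a basis over $\F_2$. For $\beta,\sigma\in\F$, let $h_\beta(\sigma)$ be the first $2\nu$ bits of $\beta\sigma$. For $\sigma\ne\sigma'$, we have $h_\beta(\sigma)=h_\beta(\sigma')$ for exactly a $1/Z$ fraction of all $\beta$.

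View $0,\dots,g$ as distinct elements of $\F$, and encode a label $f$ by the polynomial $\hat f(\mathsf{X})=\sum_{q\in[Q]}f(q)\mathsf{X}^{q-1}$. For a player $u$, define
\[
Y(u,f)=\big\{\,e\circ\alpha\circ\beta\circ h_\beta(\hat f(\alpha))\circ i\circ0^{n-s}\;:\;
e\text{ is a block owned by }u,\ \ \alpha,\beta\in\F,\ \ i\in\bits^{s-d}\big\}.
\]
This is a set of $\mu(u)W$ strings of length $n$, and the sets of different players are disjoint. The \emph{key} of an $n$-bit string is its $d$-bit prefix, parsed as $(e,\alpha,\beta,z)\in\bits^B\times\F\times\F\times\bits^{2\nu}$.

\subsection{List Decoding}

For $c\colon\F\times\F\times\bits^{2\nu}\to[0,1]$ and a polynomial $P$ over $\F$, let
\[
\mathrm{cor}(c,P)=\Exp_{\alpha,\beta}\big[c(\alpha,\beta,h_\beta(P(\alpha)))\big]-\Exp_{\alpha,\beta,z}\big[c(\alpha,\beta,z)\big],
\]
where all variables are uniform.

\begin{lemma}[Following \cite{Sud97,STV01}]\label{lem:decode}
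At most $\ell_0=16Z/\varepsilon^3$ polynomials $P$ of degree less than $Q$ satisfy $\mathrm{cor}(c,P)\ge\varepsilon$. If the values of $c$ are multiples of $1/J$, these polynomials can be listed deterministically in time $2^{O(b)}$.
\end{lemma}

\begin{proof}
For $\sigma\in\F$, let $\varphi_\sigma(\beta,z)=\mathbf{1}[z=h_\beta(\sigma)]-1/Z$. Under the standard inner product,
\[
\langle\varphi_\sigma,\varphi_{\sigma'}\rangle=\sum_\beta\big(\mathbf{1}[h_\beta(\sigma)=h_\beta(\sigma')]-1/Z\big).
\]
So these vectors are pairwise orthogonal, with squared norms at most $|\F|$. Put
\[
\rho(\alpha,\sigma)=\langle c(\alpha,\cdot,\cdot),\varphi_\sigma\rangle/|\F| .
\]
Then $\rho\le1$ and $\mathrm{cor}(c,P)=\Exp_\alpha[\rho(\alpha,P(\alpha))]$. Since $\|c(\alpha,\cdot,\cdot)\|^2\le|\F|Z$, Bessel's inequality gives $\sum_\sigma\rho(\alpha,\sigma)^2\le Z$ for each $\alpha$. Hence the set
\[
G=\{(\alpha,\sigma):\rho(\alpha,\sigma)\ge\varepsilon/2\}
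\]
has size at most $4Z|\F|/\varepsilon^2$. If $\mathrm{cor}(c,P)\ge\varepsilon$, then $(\alpha,P(\alpha))\in G$ for at least $t=\varepsilon|\F|/2$ values of $\alpha$.

There are $(t/2)(\ell_0+1)>|G|$ monomials with $\mathsf{X}$-degree less than $t/2$ and $\mathsf{Y}$-degree at most $\ell_0$. By linear algebra, some nonzero combination $\Psi(\mathsf{X},\mathsf{Y})$ of them vanishes on $G$. Our parameters satisfy
\[
64ZQ/\varepsilon^4=2^{20\Lambda^2+4\Lambda+2\nu+34}\le|\F| ,
\]
which says that $\ell_0Q\le t/2$. For each $P$ as above, $\Psi(\mathsf{X},P(\mathsf{X}))$ thus has degree less than $t$ and at least $t$ roots. It is therefore zero, and $\mathsf{Y}-P(\mathsf{X})$ divides $\Psi$. There are at most $\ell_0$ such factors.

The set $G$ and the polynomial $\Psi$ are computable in time $2^{O(b)}$. So are these factors, by the algorithm of Roth and Ruckenstein \cite{RR00} with exhaustive search for univariate roots. We then keep the polynomials with $\mathrm{cor}(c,P)\ge\varepsilon$.
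\end{proof}

\subsection{The Strategy}\label{ss:strategy}

Given a table $\cT$, player $w$ proceeds as follows.
\begin{enumerate}
\item \textbf{Read.} For each key $\kappa$, let $N_w(\kappa)$ be the number of $p\in D_w$, with multiplicity, such that $\cT(p)$ is a string with key $\kappa$. Let $c_w(\kappa)=\min\{1,N_w(\kappa)/J\}$.
\item \textbf{Decode.} Let $\cL_w$ be the set of labels $f$ such that $\mathrm{cor}(c_w(e,\cdot,\cdot,\cdot),\hat f)\ge\varepsilon$ for some block $e$.
\item \textbf{Respond.} Use Lemma~\ref{lem:labels} to choose a label $f_w$ with $f\prec f_w$ for all $f\in\cL_w$. The player's list is $Y_w=Y(w,f_w)$.
\end{enumerate}
Step 3 is possible because, by Lemma~\ref{lem:decode},
\[
|\cL_w|\le2^B\ell_0=2^{4\Lambda+\log\Lambda+2\nu+25}\le L .
\]
Note that $Y_w$ depends only on the entries $\cT(p)$ with $p\in D_w$.

\begin{theorem}[Distributed Avoidance]\label{thm:avoid}
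For every table $\cT$ and every set $\cS\subseteq\bits^n$ with $|\cS|\le W/32$, some list $Y_w$ contains a string that lies neither in $\cS$ nor in the range of $\cT$.
\end{theorem}

\begin{proof}
Suppose not, and let $Y=\bigcup_uY_u$. For each $y\in Y\setminus\cS$, fix $p(y)\in D$ with $\cT(p(y))=y$. The map $y\mapsto p(y)$ is injective.

Define a digraph on $\cP$ with an edge $u\to w$ whenever $f_u\in\cL_w$. By Step 3,
\begin{equation}\label{eq:edge}
u\to w\quad\text{implies}\quad f_u\prec f_w .
\end{equation}
Say that $y\in Y_u\setminus\cS$ is \emph{missed by $w$} if $w$ is a reader of $p(y)$ and there is no edge $u\to w$.

\begin{claim}\label{c:missed}
At most $W/32$ strings are missed by some player.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c:missed}]\renewcommand{\qedsymbol}{$\diamond$}
Fix a player $w$ and a block $e$ whose owner $u$ has no edge to $w$. For each $\alpha,\beta\in\F$, exactly $J$ strings of $Y_u$ have the key
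\[
\kappa_{\alpha,\beta}=(e,\alpha,\beta,h_\beta(\hat f_u(\alpha))).
\]
Since $y\mapsto p(y)$ is injective, at most $\min\{J,N_w(\kappa_{\alpha,\beta})\}=Jc_w(\kappa_{\alpha,\beta})$ of them are missed by $w$.

As $f_u\notin\cL_w$, we have $\mathrm{cor}(c_w(e,\cdot,\cdot,\cdot),\hat f_u)<\varepsilon$. Also $J|\F|^2=W/2^B$. So the number of strings that begin with $e$ and are missed by $w$ is at most
\begin{align*}
J|\F|^2\Exp_{\alpha,\beta}[c_w(\kappa_{\alpha,\beta})]
&\le J|\F|^2\Big(\varepsilon+\Exp_{\alpha,\beta,z}[c_w(e,\alpha,\beta,z)]\Big)\\
&\le\frac{\varepsilon W}{2^B}+\frac1Z\sum_{\alpha,\beta,z}N_w(e,\alpha,\beta,z).
\end{align*}
Summing over $e$, player $w$ misses at most $\varepsilon W+|D_w|/Z$ strings. Summing over $w$ and using \eqref{eq:readers}, the total is at most
\[
|\cP|\,\varepsilon W+\frac{R|D|}{Z}\le\frac W{64}+\frac{2R}{n}\,W\le\frac W{32}.\qedhere
\]
\end{proof}

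\begin{claim}\label{c:expand}
If $\mu(A)\ge1/8$, then $\mu(\Gamma(A))\ge7/8$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c:expand}]\renewcommand{\qedsymbol}{$\diamond$}
The lists of the players in $A$ contain at least $W/8$ strings. By Claim~\ref{c:missed} and the bound on $|\cS|$, at least $W/16$ of them lie outside $\cS$ and are missed by nobody. For each such $y$, all readers of $p(y)$ lie in $\Gamma(A)$. By \eqref{eq:readers} and $|D|\le2^s$,
\[
\mu(\Gamma(A))^R\ge\frac{W}{16\cdot2^s}=2^{-2\nu-4}.
\]
On the other hand, $(7/8)^{16}<1/8$, so $(7/8)^R<2^{-3\nu}\le2^{-2\nu-4}$.
\end{proof}

By Claim~\ref{c:expand} and Lemma~\ref{lem:cycle}, the digraph has a closed walk of positive length at most $2B\le g$. By \eqref{eq:edge}, the labels along this walk form a cycle of the kind excluded by Lemma~\ref{lem:labels}(ii). This contradiction proves the theorem.
\end{proof}

\section{Unconditional Hardness of $\MKtP$: Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}}\label{sec:main}

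We keep the parameters of Section~\ref{sec:avoid}. Let $\cA$ be as in Theorem~\ref{thm:gap}, so that it runs in time at most $2^\nu$ on $n$-bit inputs. For $p\in D$, define
\[
\cT(p)=\begin{cases}
x&\text{if $U(p)$ halts within $2^{s-|p|}$ steps with output $x\in\bits^n$,}\\
\bot&\text{otherwise.}
\end{cases}
\]
Let $Y_u$, for $u\in\cP$, be the lists that the strategy produces from this table.

\subsection{Some List Contains a Complex String}

\begin{lemma}\label{lem:complex}
There are $u\in\cP$ and $x\in Y_u$ with $\Kt(x)>s$.
\end{lemma}

\begin{proof}
Let $\cS$ be the set of $n$-bit outputs of programs shorter than $s-3\nu$. Then $|\cS|<2^{s-3\nu}\le W/32$. By \eqref{eq:len}, every $n$-bit string of complexity at most $s$ lies in $\cS$ or in the range of $\cT$. Now apply Theorem~\ref{thm:avoid}.
\end{proof}

\subsection{Implementing a Player}

Let $\overline m$ be a self-delimiting encoding of $m$ of length $2\log m+O(1)$. The string $u$ below needs no delimiter, since it ends where the input ends.

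\begin{lemma}\label{lem:player}
There is a machine $V$ with the following property. For all large $m$ and all $u\in\cP$, if $\cA$ rejects some string of $Y_u$, then $V$ on input $\overline m\circ u$ outputs such a string with $a$-cost $O(\nu^{a+2}\mu(u)2^s)$.
\end{lemma}

\begin{proof}
The machine $V$ has the transition tables of $U$ and $\cA$ built in. It uses \emph{small} tapes, on which it visits $2^{O(\nu)}$ cells, and \emph{large} tapes, on which it visits $2^{O(\Lambda^2)}$ cells. A step that moves heads only on small tapes adds $O(\nu^a)$ to the $a$-cost, and any step adds $O(\Lambda^{2a})$.

Write $\mu=\mu(u)$. By \eqref{eq:sizes} and $\mu\ge2^{-2\Lambda}$, any work that takes $2^{O(\Lambda^2)}$ steps has $a$-cost at most $\mu2^s$. This covers computing the parameters and constructing $\F$ by exhaustive search. There are four further tasks.

\medskip\noindent\emph{Running the programs.} Fix a length $\ell\in[s-3\nu,s-m]$ and an index $j\in[R]$. The programs of length $\ell$ whose $j$-th reader is $u$ form a subcube of size $\mu2^\ell$. The machine enumerates this subcube, runs $U$ on each program for $\tau=2^{s-\ell}$ steps, checks the length of the output, and erases the tapes it used.

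Since $\ell\le n\le\tau\le2^{3\nu}$, this takes $O(\tau)$ steps per program, all on small tapes. There are at most $3\nu R=O(\nu^2)$ pairs $(\ell,j)$, so the total $a$-cost is $O(\nu^{a+2}\mu2^s)$.

\medskip\noindent\emph{Counting keys.} The key of each $n$-bit output is appended to a buffer on a large tape. Whenever the buffer holds $2^{2d}$ keys, $V$ merge-sorts it, at $O(d^2)$ steps per key. It then updates a table of $2^d$ counters of $s+1$ bits each, in one pass over the table and the buffer, and empties the buffer. This pass takes $O(d)$ steps per key, plus $O(2^ds)=O(2^{2d})$ steps.

Thus $N_u$ is computed in $O(d^2)$ steps per key, plus $2^{O(d)}$ steps for initialization and the last batch. The $a$-cost per key is $O(d^2\Lambda^{2a})=O(\Lambda^{2a+4})$, which is at most $n$ by \eqref{eq:sizes}. There are at most $|D_u|\le2R\mu2^s/n$ keys, so the total is $O(\nu\mu2^s)$.

\medskip\noindent\emph{Choosing the label.} By Lemmas~\ref{lem:decode} and~\ref{lem:labels}, computing $\cL_u$ and $f_u$ takes $2^{O(\Lambda^2)}$ steps. So does writing down all the keys that occur in $Y_u$.

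\medskip\noindent\emph{Searching the list.} The machine enumerates $Y_u$, runs $\cA$ on each string, and outputs the first one rejected. The $a$-cost per string is $O(2^\nu\Lambda^{2a})\le2^{2\nu}$. Since $|Y_u|=\mu2^{s-2\nu}$, the total is at most $\mu2^s$.
\end{proof}

\subsection{Completing the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $u$ and $x\in Y_u$ from Lemma~\ref{lem:complex}, so that $\Kt(x)>s$. If $\cA$ accepts $x$, we are done. Otherwise, by Lemma~\ref{lem:player}, $V$ on input $\overline m\circ u$ outputs a string $x'$ that $\cA$ rejects, with $a$-cost
\[
O\big(\nu^{a+2}\cdot2^{s-|u|}/\Lambda\big)=O\big(2^{s-|u|}/\nu^2\big).
\]
This bound also dominates the length of the input. Since $U$ is locally efficient,
\begin{align*}
\Kt(x')&\le\big(|u|+2\log m\big)+\big(s-|u|-2\log\nu\big)+O(1)\\
&\le s-2\delta m+2\log m+O(1).
\end{align*}
For large $m$, this is at most $s-\delta\log n$.
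\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:gap} with $\eta=40/41$ and $s(n)=\lceil\gamma n\rceil-1$, and let $\delta_0$ be the resulting exponent. An algorithm for $\mathcal{R}_{\Kt[\gamma n]}$ decides whether $\Kt(x)\le s(|x|)$, and so does an algorithm for $\MKtP$, using one query of length $O(|x|)$. Hence neither can run in time $O(2^{n^\delta})$ for any $\delta<\delta_0$. For $a=1$ we have $\delta_0=1/41$.
\end{proof}

\section{Relativization Barrier for Larger Gaps: Proof of Theorem~\ref{thm:oracle}}

For oracle machines, we treat the query tape like any other tape in Definition~\ref{def:local}.

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Theorem~\ref{thm:avoid} holds for arbitrary tables, and Lemma~\ref{lem:player} uses $U$ and $\cA$ only as subroutines, whose queries have length $2^{O(\nu)}$. So the proof of Theorem~\ref{thm:gap} is valid relative to any oracle.

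We construct $\cO$ in stages. It has a bit $F(x,k)$ for each string $x$ and integer $k\ge0$. For each string $y$ it also has a \emph{slot} named $y$, which is an infinite sequence of bits that can hold a self-delimiting encoding of a string. Initially everything is undefined. Stage $k=0,1,2,\dots$ has three steps.
\begin{enumerate}
\item Run $U$ on every program $p$ with $|p|\le k$ for $2^{k-|p|}$ steps. If it queries an undefined slot, fill that slot with zeros. If it queries an undefined bit $F(x,k')$, set that bit to $1$ and \emph{mark} $x$ in this stage.
\item Set $F(x,k)=1$ for every $x$ output in Step 1. Set all remaining undefined bits $F(\cdot,k)$ to $0$.
\item Write each string marked in this stage into its own undefined slot, choosing a name of length $k+1+\lceil\log(k+1)\rceil$.
\end{enumerate}
Anything left undefined is set to $0$.

Each slot defined by the end of stage $k$ is due to a different query. Fewer than $\sum_{j\le k}(j+1)2^j<(k+1)2^{k+1}$ queries have been made by then, so Step 3 is always possible. A bit $F(\cdot,k)$ receives the value $0$ only at the end of Step 2 of stage $k$, so no defined bit ever changes. The runs in Step 1 therefore agree with the runs under the final oracle.

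If $\Kt^\cO(x)\le k$, then $F(x,k)=1$ by Step 2. Conversely, suppose that $F(x,k)=1$. If this bit was set in Step 2, then $\Kt^\cO(x)\le k$. Otherwise $x$ was marked in a stage no later than $k$, and it is stored in a slot whose name has length $k+O(\log(k+2))$. A fixed machine prints $x$ from this name in time $\poly(|x|+k)$, so
\[
\Kt^\cO(x)\le k+O(\log(|x|+k+2)).
\]
The algorithm outputs the least $k$ with $F(x,k)=1$. This $k$ is at most $\Kt^\cO(x)=O(|x|)$, so the algorithm runs in polynomial time and has the stated accuracy.
\end{proof}

\section{Hardness Under Other Conventions: Proof of Theorem~\ref{thm:other}}\label{sec:other}

It suffices to prove the conclusion of Theorem~\ref{thm:gap} in each setting. Inequality \eqref{eq:len} holds in both.

\begin{proof}[Proof of Item (i)]
Define $\cT$ as in Section~\ref{sec:main}, except that $\cT(p)=\bot$ unless $p$ begins with a machine encoding of length at most $4\nu/\xi$. By sparsity, the number of programs of length at most $s$ with a longer encoding is
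\[
\sum_{\ell\le s}\ \sum_{i>4\nu/\xi}O(2^{(1-\xi)i})\cdot2^{\ell-i}=O(2^{s-4\nu}).
\]
Add their outputs to $\cS$. We still have $|\cS|\le W/32$, so Lemma~\ref{lem:complex} holds.

By \cite{HS66}, a fixed machine can parse any remaining $p\in D$ and simulate it for $\tau=2^{s-|p|}$ steps in time $O(\tau\nu^a)$. Here the constant $a$ depends only on the encoding, and we choose the parameters using this $a$. The accounting in Lemma~\ref{lem:player} now shows that $V$ runs for $O(\nu^{a+2}\mu(u)2^s)$ steps. The program $\langle V\rangle\circ\overline m\circ u$ is charged exactly this running time, so the final calculation is unchanged.
\end{proof}

\begin{proof}[Proof of Item (ii)]
Use the parameters of Section~\ref{sec:avoid} with $a=1$, so that $\delta\le\eta/3$.

Consider the programs of length $\ell$ in which $\langle M\rangle$ has length $i$. These two numbers determine $j=|\alpha|$, and $j\le\ell-i-2\log(j+1)$. So there are $O(2^{\ell-\xi i}/(j+1)^2)$ such programs. For large $\ell$, either $j\ge\ell/2$ or $i\ge\ell/3$. Summing over $i$, all programs of length $\ell$ lie in a set of $O(2^\ell/\ell^2)$ strings, which can be listed at $O(\ell)$ steps per element.

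A single player now suffices. On input $\overline m$, a machine $V$ runs $U$ on each listed $p\in D$ for $2^{s-|p|}$ steps. This takes $O(\nu2^s/s^2)$ steps and yields $O(2^s/(ns^2))$ outputs of length $n$. The machine sorts their $2\nu$-bit prefixes, at $O(\nu s)$ steps each, and finds the least frequent $z\in\bits^{2\nu}$. This prefix occurs at most $W/2$ times.

Programs shorter than $s-3\nu$ have at most $W/32$ outputs. Hence one of the $W$ strings $z\circ i\circ0^{n-s}$, with $i\in\bits^{s-2\nu}$, has complexity above $s$. If $\cA$ accepts it, we are done. Otherwise $V$ outputs the first of these strings that $\cA$ rejects, say $x'$, after $O(W2^\nu)$ further steps.

The total running time is $t=O(\nu2^s/s^2)$, and $U$ simulates it in $O(t\log t)=O(\nu2^s/s)$ steps. Therefore
\[
\Kt(x')\le s-\log s+\log\nu+O(\log m)\le s-(\eta-\delta)m+O(\log m)\le s-\delta\log n .\qedhere
\]
\end{proof}

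\end{document}
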